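# The second boundary value problem for Monge–Ampère type equations without uniform convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global second derivative estimates for the second boundary value problem under the weak condition A3w, for domains which are $c$-convex but not necessarily uniformly so. Solutions are $C^{2,\alpha}$ up to the boundary when the domains are $C^{1,\alpha}$ and the densities are $C^\alpha$. For Dini continuous densities they are $C^2$ when the boundary normals have modulus of continuity $\exp(-|\log r|^{1/2})$. The exponent $1/2$ is sharp in dimensions $n\ge3$, even for the quadratic cost, so $C^{1,\mathrm{Dini}}$ boundaries do not suffice. We also obtain global Hölder and Sobolev estimates for optimal mappings with no smoothness assumption on the domains.

## 1. Introduction

We study the regularity up to the boundary of solutions of the Monge–Ampère type equations generated by a cost function. Our aim is to remove uniform convexity from the global estimate of Trudinger and Wang [TW1], and to find how much smoothness of the data that estimate needs.

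Let $\Omega,\Omega^*$ be bounded domains in $\mathbb R^n$, $n\ge2$, and let $c$ be of class $C^4$ near $\overline\Omega\times\overline\Omega{}^*$. Our first two conditions are:

**(A1)** $c_x(x,\cdot)$ is injective on $\Omega^*$ for each $x\in\Omega$, and $c_y(\cdot,y)$ is injective on $\Omega$ for each $y\in\Omega^*$.

**(A2)** $\det c_{x,y}\ne0$ on $\overline\Omega\times\overline\Omega{}^*$.

Define $Y$ by $c_x(x,Y(x,p))=p$, and put $A(x,p)=c_{xx}(x,Y(x,p))$. The third condition, which is symmetric in $x$ and $y$ [TW1], is:

**(A3w)** $\mathcal F(x,p;\xi,\eta):=D_{p_kp_l}A_{ij}(x,p)\xi_i\xi_j\eta_k\eta_l\ge0$ for $x\in\Omega$, $p\in c_x(x,\Omega^*)$ and $\xi\perp\eta$.

Writing $Tu=Y(\cdot,Du)$, we consider the problem
$$\det\{D^2u-A(\cdot,Du)\}=|\det c_{x,y}(\cdot,Tu)|\,\psi(\cdot,u,Du)\quad\text{in }\Omega,\tag{1.1}$$
$$Tu(\Omega)=\Omega^*.\tag{1.2}$$
A solution is *elliptic* if $D^2u>A(\cdot,Du)$. The domains are *mutually $c$-convex* if the sets $c_y(\Omega,y)$, $y\in\Omega^*$, and $c_x(x,\Omega^*)$, $x\in\Omega$, are all convex.

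For second derivative bounds we assume that both boundaries are $C^1$, with unit normals $\gamma$ satisfying
$$|\gamma(x)-\gamma(x')|\le K_0\exp\big(-\kappa_0\big|\log|x-x'|\big|^{1/2}\big),\qquad |x-x'|<1,\tag{1.3}$$
for some $K_0,\kappa_0>0$. Every $C^{1,\alpha}$ domain has this property. Our main estimate is the following.

**Theorem 1.1.** *Let $c$ satisfy A1, A2, A3w, and let $\Omega,\Omega^*$ be mutually $c$-convex and satisfy (1.3). Let $\psi$ be positive and locally Dini continuous on $\overline\Omega\times\mathbb R\times\mathbb R^n$. Then every elliptic solution $u\in C^2(\Omega)$ of (1.1), (1.2) belongs to $C^2(\overline\Omega)$, and*
$$|D^2u|\le C,\tag{1.4}$$
*where $C$ depends on $c,\psi,\Omega,\Omega^*$ and $\sup|u|$. If the domains are $C^{1,\alpha}$ and $\psi$ is locally $C^\alpha$, $0<\alpha<1$, then also $\|u\|_{C^{2,\alpha}(\overline\Omega)}\le C$.*

Now let $f,g$ be densities on $\Omega,\Omega^*$, bounded between positive constants, with $\int_\Omega f=\int_{\Omega^*}g$. The *optimal mapping* $T$ maximizes $\int c(x,Tx)f\,dx$ among the mappings which push $f$ forward to $g$.

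**Theorem 1.2.** *Let $c,\Omega,\Omega^*$ be as in Theorem 1.1 and let $f,g$ be Dini continuous. Then (1.1), (1.2), with $\psi=f/g\circ Y$, has an elliptic solution $u\in C^2(\overline\Omega)$, unique up to a constant. The optimal mapping is $Tu$, and it is a $C^1$ diffeomorphism of $\overline\Omega$ onto $\overline\Omega{}^*$. It is a $C^{1,\alpha}$ diffeomorphism if the domains are $C^{1,\alpha}$ and $f,g\in C^\alpha$.*

Below the level of bounded second derivatives, no smoothness of the domains is required.

**Theorem 1.3.** *Let $c$ satisfy A1, A2, A3w and let $\Omega,\Omega^*$ be mutually $c$-convex.*

*(i) $T$ is a homeomorphism of $\overline\Omega$ onto $\overline\Omega{}^*$, and $T,T^{-1}$ are Hölder continuous.*

*(ii) If $f,g$ are uniformly continuous, then $T,T^{-1}$ are globally of class $C^\beta\cap W^{1,p}$ for all $\beta<1$ and $p<\infty$.*

*The estimates depend on $f,g$ only through their bounds and, in (ii), their modulus of continuity.*

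Linear theory suggests replacing (1.3) by Dini continuity of the normals. This is not possible.

**Theorem 1.4.** *Let $n\ge3$, $0<\theta<1/2$ and $c=x\cdot y$. There are bounded convex $C^1$ domains, whose normals have modulus of continuity $C\exp(-|\log r|^\theta)$, and a positive Dini continuous function $f$ on $\overline\Omega$, for which the convex solution of $\det D^2u=f$, $Du(\Omega)=\Omega^*$, has unbounded second derivatives.*

We do not settle whether Dini normals suffice when $n=2$, or when the densities are Hölder continuous.

The estimate (1.4) was proved in [TW1] for uniformly $c$-convex $C^4$ domains and $\psi\in C^2$. For the quadratic cost, the global theory is due to Delanoë [D], Caffarelli [C2, C3] and Urbas [U], and uniform convexity was removed by Chen, Liu and Wang [CLW]. For that cost, Collins and Tong [CT] obtained $C^{2,\alpha}$ estimates in convex $C^{1,\alpha}$ domains. Theorem 1.3(ii) was proved for it by Chen, Li and Wang [CLiW], following [SY, CT].

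For general costs there are two closest results. Hong and Wang [HW] prove $C^{2,\alpha}$ regularity in mutually $c$-convex $C^{1,\alpha}$ domains, for smooth costs satisfying the strict condition A3 of [MTW]. Li, Wang and Wang prove global Sobolev and Hölder estimates under A3w for uniformly $c$-convex domains; we rely on the account of their work in [JLLS]. Our theorems need neither kind of strictness. The threshold (1.3) and Theorem 1.4 appear to be new even for the quadratic cost.

Hölder estimates under A3w are known in the interior [FKM, GK] and on closed manifolds [O]. Neither A3w nor $c$-convexity can be omitted [L, MTW], and mere continuity of $\psi$ does not give (1.4) [W].

The paper is arranged as follows. Section 2 records a convexity property implied by A3w, from which we derive Theorem 1.3(i) in Section 3. Section 4 contains our main tool, a monotonicity formula involving only first derivatives, which controls the shape of sections. In Section 5 we prove obliqueness of blow-up limits and identify them. Sobolev estimates follow in Section 6 and second derivative estimates in Section 7. The proofs of Theorems 1.1 and 1.2 are completed in Section 8, and the example is constructed in Section 9.

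## 2. Convexity along $c$-segments

In Sections 2 to 8 we assume A1, A2, A3w and mutual $c$-convexity. Each statement has a dual, with $x$ and $y$ interchanged. Constants $C$ depend only on $c,\Omega,\Omega^*$, the bounds on $f,g$ and, from Section 4 on, their modulus of continuity. We write $a\approx b$ for $C^{-1}a\le b\le Ca$.

By A1, A2 and the convexity of $c_y(\Omega,y)$,
$$|c_y(x,y)-c_y(x',y)|\approx|x-x'|.\tag{2.1}$$
This persists on the closures. So for each $y\in\overline\Omega{}^*$ the map $c_y(\cdot,y)$ is a $C^3$ chart near $\overline\Omega$, with uniform bounds, in which $\Omega$ is convex. We call these the *$y$-coordinates*. In particular $\Omega$ is a Lipschitz domain.

Let $x_t$, $0\le t\le1$, be a segment in the $y_0$-coordinates, and put
$$\varphi(t)=c(x_t,y)-c(x_t,y_0),\qquad p=c_x(x_t,y),\qquad p_0=c_x(x_t,y_0).$$
Then $\varphi'=(p-p_0)\cdot\dot x$. Differentiating $c_y(x_t,y_0)$ twice gives $\ddot x_k=-D_{p_k}A_{ij}(x_t,p_0)\dot x_i\dot x_j$. Hence, by Taylor's formula,
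$$\varphi''=\int_0^1(1-s)\,\mathcal F\big(x_t,p_0+s(p-p_0);\dot x,p-p_0\big)\,ds.$$
Splitting $\eta$ along $\xi$ and $\xi^\perp$, we see from A3w that $\mathcal F\ge-C|\xi||\eta||\xi\cdot\eta|$. Therefore
$$\varphi''\ge-\kappa|\varphi'|,\qquad\kappa=C|x_1-x_0||y-y_0|.\tag{2.2}$$

Suppose $\varphi(0)\le m$ and $\varphi(1)\le m+r$. Let $\chi$ solve $\chi''=-\kappa|\chi'|$ with $\chi(0)=m$, $\chi(1)=m+r$. Then $\chi'$ lies between $e^{-\kappa}r$ and $e^\kappa r$, and $\varphi\le\chi$ by the maximum principle. Taking equal boundary values, we obtain
$$\varphi'(1)\ge e^{-\kappa}\big(\varphi(1)-\varphi(0)\big)\quad\text{if }\varphi(1)\ge\varphi(0).\tag{2.3}$$

Call a function $F$ on a convex set *$M$-convex* if, along all segments and for all real $m,r$,
$$F(x_0)\le m,\quad F(x_1)\le m+r\quad\Longrightarrow\quad F(x_t)\le m+t\max\{Mr,r/M\}.\tag{2.4}$$
We have proved the following.

**Lemma 2.1.** *There is $M\ge1$ such that all the functions $c(\cdot,y)-c(\cdot,y_0)$ are $M$-convex in the $y_0$-coordinates.*

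This is a form of Loeper's maximum principle [L] and of the quantitative quasiconvexity in [GK]. For inequalities of the type (2.2) see [TW2, V], and for the use of these coordinates see [FKM, Li].

Suprema of $M$-convex functions are $M$-convex, and their sublevel sets are convex. If $F$ is $M$-convex and $F(0)\le0$, then
$$\{F\le Nh\}\subset MN\{F\le h\}\qquad(N\ge1,\ h>0).\tag{2.5}$$

We next recall Kantorovich duality [MTW, V]. There are Lipschitz, semiconvex *potentials* $u,v$ with
$$u(x)=\max_{y\in\overline\Omega{}^*}\{c(x,y)-v(y)\},\qquad v(y)=\max_{x\in\overline\Omega}\{c(x,y)-u(x)\},$$
such that the optimal plan is concentrated on the zero set $\Gamma$ of
$$\rho(x,y)=u(x)+v(y)-c(x,y)\ge0.$$
Almost every $x$ has exactly one partner in $\Gamma$, namely $Tx$, and almost every $y$ has exactly one partner. Consequently, for compact $K\subset\overline\Omega$, the set $\Gamma(K)$ of partners of points of $K$ satisfies
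$$\int_{\Gamma(K)}g=\int_Kf.\tag{2.6}$$
By Lemma 2.1, $\rho(\cdot,y)$ is $M$-convex in the $y$-coordinates. The *sections*
$$S_h(y)=\{x\in\overline\Omega:\rho(x,y)\le h\}$$
are thus convex in those coordinates, and in particular connected. The dual sections are denoted by $S_h^*(x)$.

## 3. Global Hölder estimates

As in [C2], we compare the mass of a section with that of its image. Here all constructions stay inside the two domains.

Fix $y_0\in\overline\Omega{}^*$ and $h>0$. Put $K=S_h(y_0)$ and $\varphi_y=c(\cdot,y)-c(\cdot,y_0)$, so that
$$\varphi_y(x)-\varphi_y(x')=\rho(x,y_0)-\rho(x',y_0)-\rho(x,y)+\rho(x',y).\tag{3.1}$$
In the $y_0$-coordinates let $z+\mathcal B\subset K\subset z+n\mathcal B$ be the John ellipsoid, and let $K'=z+\frac12\mathcal B$.

Suppose $(x',y)\in\Gamma$ with $x'\in K'$, and let $m=\max_K\varphi_y$. By (3.1), $\varphi_y(x')\ge m-h$. Given $x\in K$, we can write $x'=(1-t)x''+tx$ with $x''\in K$ and $t=1/(2n+2)$. Then (2.4) gives $\varphi_y(x')\le m-t(m-\varphi_y(x))/M$. Thus
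$$\operatorname{osc}_K\varphi_y\le C_1h\quad\text{for }y\in\Gamma(K'),\qquad C_1=(2n+2)M.\tag{3.2}$$
By (2.4) again, $D\varphi_y(z)$ lies in $MC_1h$ times the polar of $\mathcal B$. The map $y\mapsto D\varphi_y(z)$ is bi-Lipschitz, so $|\Gamma(K')|\le Ch^n/|K|$. From (2.6) we conclude that
$$|S_h(y_0)|\le Ch^{n/2}.\tag{3.3}$$

Next fix $x_1\in S_{h/2}(y_0)$ and use the $x_1$-coordinates on $\overline\Omega{}^*$. The functions
$$l_x(y)=\varphi_y(x)-\varphi_y(x_1),\qquad G=\max_{x\in K}l_x\ge0$$
are $M$-convex and vanish at $y_0$.

If $G(y)\le h/4$, then (3.1) shows that the connected set $\{\rho(\cdot,y)\le\rho(x_1,y)\}$ misses $\{\rho(\cdot,y_0)=h\}$. This set therefore lies in $K$, and $y\in\Gamma(K)$. By (2.5) and (2.6), the convex set $P=\{G\le C_1h\}$ has $|P|\le C|K|$. By (3.2) it contains $\Gamma(K')$, which consequently fills a fixed fraction of $P$.

It follows that there is a fixed $t>0$ such that $(1-t)P+ty$ meets $\Gamma(K')$ for every $y\in P$. For $x\in K$ we have $l_x\le C_1h$ on $P$ and $l_x\ge-C_1h$ on $\Gamma(K')$. Applying (2.4) at a common point, we find
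$$-C_1h\le C_1h-\frac tM\big(C_1h-l_x(y)\big).$$
Hence $l_x\ge-Ch$ on $P$.

For arbitrary $y$, the point $(1-s)y_0+sy$ with $s=h/(h+MG(y))$ belongs to $P$. If $l_x(y)<0$, then (2.4) gives $-Ch\le s\,l_x(y)/M$. We have proved
$$\operatorname{osc}_{S_h}\varphi_y\le C_2\Big(h+\max_{S_h}\varphi_y-\varphi_y(x_1)\Big)\qquad(x_1\in S_{h/2},\ y\in\overline\Omega{}^*).\tag{3.4}$$

Choosing $x_1$ to maximize $\varphi_y$ on $S_{h/2}$, we obtain
$$\operatorname{osc}_{S_{h/2}}\varphi_y\le(1-C_2^{-1})\operatorname{osc}_{S_h}\varphi_y+h.$$
By iteration, $\operatorname{osc}_{S_h}\varphi_y\le Ch^\delta$ for some $\delta>0$ and all $y$. Now the function $c(x,\cdot)-c(x',\cdot)$ has gradient at least $|x-x'|/C$ and Hessian at most $C|x-x'|$. Its oscillation on a fixed ball in $\Omega^*$ is therefore at least $|x-x'|/C$. With the dual statement, this gives
$$\operatorname{diam}S_h(y_0),\ \operatorname{diam}S_h^*(x_0)\le Ch^\delta.\tag{3.5}$$

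Thus $\Gamma$ is the graph of a homeomorphism $T:\overline\Omega\to\overline\Omega{}^*$, and $u\in C^1(\overline\Omega)$ with $Du=c_x(\cdot,T)$. By invariance of domain, $T(\Omega)=\Omega^*$. Since $\rho(x',Tx)\le C|x-x'|$, (3.5) shows that $T$ is $C^\delta$, and likewise $T^{-1}$.

Finally let $x,x_1\in S_{h/2}(y_0)$ and take $y=Tx_1$. By (3.1) the right side of (3.4) is at most $2C_2h$. Then (3.1) gives $\rho(x,Tx_1)\le Ch$. We summarize as follows.

**Theorem 3.1.** *Theorem 1.3(i) holds, together with (3.3)–(3.5). Moreover $d(x,x')=\rho(x,Tx')$ satisfies*
$$d(x,x_1)\le C\max\{d(x,x_0),d(x_1,x_0)\}.\tag{3.6}$$
*In particular $d(x,x')\approx d(x',x)$.*

## 4. A monotonicity formula

From now on $f,g$ have a modulus of continuity $\omega$, with $\omega(r)\ge r$ for $r\le1$. Fix $\beta\in(0,1)$, with $\beta>\alpha$ in the Hölder case. Replacing a bounded modulus $\omega$ by $\int_1^\infty\omega(rt)t^{-1-\beta}dt$, we may assume that $\omega(r)/r^\beta$ is nonincreasing. This preserves both the Dini condition and the bound $\omega\le Cr^\alpha$.

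Fix $x_0\in\overline\Omega$ and $y_0=Tx_0$, and put
$$U=\rho(\cdot,y_0),\qquad V=\rho(x_0,\cdot),$$
$$\tilde c(x,y)=c(x,y)-c(x,y_0)-c(x_0,y)+c(x_0,y_0).$$
Then $\rho=U+V-\tilde c$. We use the $y_0$-coordinates on $\Omega$ and the $x_0$-coordinates on $\Omega^*$. After translations and a linear change of $y$, we have $x_0=y_0=0$ and $\tilde c_{x,y}(0,0)=I$.

In these *normal coordinates* both domains are convex and the densities have modulus $C\omega$. Also $\tilde c_y(x,0)=x$ and $\tilde c_x(0,y)=y$, so that
$$|D_x^iD_y^j(\tilde c-x\cdot y)|\le C|x|^{2-i}|y|^{2-j},\qquad0\le i,j\le2.\tag{4.1}$$
Applying (2.3) to $\tilde c(tx,Tx)$, we obtain
$$x\cdot DU(x)\ge e^{-C|x||Tx|}\big(U(x)+V(Tx)\big).\tag{4.2}$$

The idea of controlling sections by a monotone mass ratio is due to Collins and Tong [CT], and that of averaging non-summable errors over scales to [CLiW]. The formula of [CT] comes from a computation with second derivatives. Ours uses only (4.2), and is closer in form to the Mahler type functional for cones in [CFT].

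For $0<h\le1$ set
$$a=U/h,\qquad b=V\circ T/h,\qquad\zeta(t)=(1-t)_+,\qquad d\mu=f\,dx.$$
Let $w=1$, or $w=(x\cdot\xi)^2$ with $|\xi|=1$, and let $k$ be the degree of $w$. Since $\Omega$ is convex and $0\in\overline\Omega$,
$$\int_\Omega\operatorname{div}\big(x\,w\,\zeta(a)^2\big)\,dx\ge0.$$
We insert (4.2). The resulting integrands are nonnegative and supported in $S_h$, so (3.5) allows us to replace $dx$ by $d\mu$. This gives
$$2\int w\,(a+b)\zeta(a)\,d\mu\le(n+k+\varepsilon)\int w\,\zeta(a)^2d\mu,\qquad\varepsilon=C\omega(h^\delta).\tag{4.3}$$
For $w=1$, the dual inequality is (4.3) with $a$ and $b$ interchanged. Define
$$J(h)=\int\big(\zeta(a)^2+\zeta(b)^2\big)d\mu,\qquad\mathcal E(h)=\frac2J\int(a-b)\big(\zeta(b)-\zeta(a)\big)d\mu\ge0.$$
We add the two inequalities and use the identity
$$(a+b)(\zeta(a)+\zeta(b))=2\big(a\zeta(a)+b\zeta(b)\big)+(a-b)(\zeta(b)-\zeta(a)).$$
The result is the monotonicity formula
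$$2hJ'\le(n+\varepsilon-\mathcal E)J.\tag{4.4}$$

Since $a\approx b$, (2.5) and (3.3) give $J\approx|S_h|\le Ch^{n/2}$, while $J(1)\approx1$. Write $\ell=\log(1/h)$ and regard $\varepsilon,\mathcal E$ as functions of $\ell$. Integrating (4.4), we obtain
$$\int_0^\ell\mathcal E\le C+\int_0^\ell\varepsilon.\tag{4.5}$$

Now take $w=(x\cdot\xi)^2$ and $I(h)=\int w\zeta(a)^2d\mu$. By (2.5) and the convexity of $S_h$, we have $I\approx|S_h|\max_{S_h}w$. On the set $\{b<a<1\}$ the integrand of $\mathcal E$ is $(a-b)^2$. Hence (4.3) and the Schwarz inequality yield
$$2hI'=2\int w(a+b)\zeta(a)\,d\mu+2\int w(a-b)\zeta(a)\,d\mu\le\big(n+2+\varepsilon+C\sqrt{\mathcal E}\big)I.$$
Integrating and using (3.3), we find
$$\max_{S_h}|x\cdot\xi|\ge C^{-1}\sqrt h\,\exp\Big(-C\int_0^\ell\big(\varepsilon+\sqrt{\mathcal E}\big)\Big).$$
As $0\in S_h$, this bounds every semi-axis of the John ellipsoid of $S_h$ from below. By (3.3) they are then also bounded from above. Let $E=E(x_0,h)\ge1$ be the least number such that all the semi-axes lie in $[\sqrt h/E,\,E\sqrt h]$. We have shown that
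$$\log E\le C+C\int_0^\ell\big(\varepsilon+\sqrt{\mathcal E}\big).\tag{4.6}$$

By (4.5) and the Schwarz inequality, $\log E=o(\ell)$. So for every $\tau>0$,
$$|x|^{2+\tau}+|Tx|^{2+\tau}\le C_\tau\big(U(x)+V(Tx)\big)\le C_\tau|x||Tx|.$$
If $\omega$ is Dini, then $\int_0^\infty(\varepsilon+\mathcal E)\le C$, and Hardy's inequality applies to (4.6). We thus have the following theorem.

**Theorem 4.1.** *As $h\to0$, $E(x_0,h)=h^{-o(1)}$, uniformly in $x_0$. For every $\tau>0$, the maps $T,T^{-1}$ are $C^{1-\tau}$, and $d(x,x')\le C_\tau|x-x'|^{2-\tau}$. If $\omega$ is Dini, then*
$$\int_1^\infty\Big(\frac{\log E(x_0,e^{-\ell})}{\ell}\Big)^2d\ell\le C.\tag{4.7}$$

The bound (4.7) is the source of the exponent $1/2$ in (1.3).

## 5. Obliqueness and blow-up

Given $h>0$ and an invertible matrix $L$, we *rescale* the normal coordinates by substituting $Lx$ for $x$ and $hL^{-T}y$ for $y$. We divide $U,V,\tilde c$ by $h$, and divide both measures by the constant which makes $f(0)=1$. The rescaled objects keep their names.

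Let $H$ be $\mathbb R^n$ or $\mathbb R^n_+=\{x_n>0\}$. We say that a rescaled problem has *error at most $\eta$ in $B_r$* if:

- both domains lie in $H$ and contain $B_r\cap(H+\eta re_n)$;
- $|f-1|\le\eta$ on $\Omega\cap B_r$, and $|g-1|\le\eta$ on $\Omega^*\cap B_r$;
- $|D^j(\tilde c-x\cdot y)|\le\eta r^{2-j}$ for $j\le2$ on the product of these two sets.

For small $\eta$ we then have, wherever $x,Tx\in B_r$,
$$|DU-T|\le\eta r,\qquad\Delta U\ge n-C\eta,\tag{5.1}$$
the second inequality in the sense of distributions. Indeed $U$ is semiconvex, so $DU$ and $T$ are differentiable almost everywhere and the singular part of $\Delta U$ is nonnegative. At points of differentiability, $D^2U-\tilde c_{xx}=\tilde c_{x,y}DT$ is nonnegative, with determinant $|\det\tilde c_{x,y}|f/g\circ T$. The arithmetic-geometric mean inequality now gives (5.1).

When (1.3) is assumed, put $\varpi(r)=\exp(-\kappa_0|\log r|^{1/2})$ and choose $\omega\ge\sqrt\varpi$. This is compatible with the Dini condition. In the Hölder case take instead $\varpi=r^\alpha$ and $\omega=Cr^\alpha$.

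**Lemma 5.1.** *Consider a sequence of base points $x_0$, heights $h\to0$, and densities with fixed bounds and modulus. Suppose that either*

*(I) $\operatorname{dist}(x_0,\partial\Omega)\ge h^{1/4}$, and $H=\mathbb R^n$; or*

*(II) (1.3) holds, $x_0\in\partial\Omega$, $\log E(x_0,h)=o(\sqrt\ell)$, and $H=\mathbb R^n_+$.*

*Then along a subsequence there are matrices $L$, with singular values $h^{1/2+o(1)}$, such that after rescaling $U-\frac12|x|^2\to0$ uniformly on bounded subsets of $\overline\Omega$. For each $R$, the error in $B_r$ is eventually at most $C\omega(h^{1/4}r)$ for all $r\le R$.*

*Proof.* First choose $L$ so that the John ellipsoid of $S_h$ becomes a unit ball. By (4.1) the error in the cost is at most $h^{1-o(1)}r^2$ in $B_r$. The relative oscillation of each density there is at most $C\omega(h^{1/4}r)$.

In case (I), Theorem 4.1 gives $\operatorname{dist}(y_0,\partial\Omega^*)\ge h^{1/3}$, so both rescaled domains exhaust $\mathbb R^n$. In case (II), they lie in their tangent half-spaces $\{\nu\cdot x>0\}$ and $\{\nu^*\cdot y>0\}$, where $|\nu|=|\nu^*|=1$. They fill these half-spaces in $B_r$ except for a strip of width
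$$CE^2\varpi(h^{1/3}r)\,r\le C\omega(h^{1/4}r)\,r.$$
We may assume that $\nu$ and $\nu^*$ converge.

*Compactness.* We claim that the rescaled $T$ and $T^{-1}$ are locally bounded. Before rescaling, $\tilde c\le2h$ on $S_h\times S_h^*$, so (3.4) with $x_1=x_0$ gives $|\tilde c|\le Ch$ there. After rescaling, $\{U\le1\}$ lies in $B_{2n}$ and contains a unit ball. Hence, by (4.1), $\{V\le1\}$ is bounded as well.

By (4.2) and (3.6), $x\cdot DU\ge(1+\delta_1)U$ for a fixed $\delta_1>0$ in a fixed neighbourhood of the unscaled origin, and similarly for $V$. If one of the rescaled points $x$ and $y=Tx$ stays bounded, then both unscaled points have size at most $h^{1/2-o(1)}$, by Theorem 4.1. Therefore
$$C^{-1}\big(|x|^{1+\delta_1}+|y|^{1+\delta_1}\big)-2\le U(x)+V(y)=x\cdot y+o(1).$$
This proves the claim.

Comparing masses, we see that the rescaled $g(0)$ stays between positive constants. Along a subsequence, $U$ converges locally uniformly to a convex function $U_\infty\ge0$, which vanishes at $0$ and tends to infinity at infinity. Also $T\to DU_\infty$ almost everywhere. By the claim we may pass to the limit against compactly supported test functions. Thus $DU_\infty$ pushes Lebesgue measure on the limit source to a positive multiple of Lebesgue measure on the limit target.

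*Obliqueness.* In case (II) it follows that $\nu^*\cdot DU_\infty\ge0$ in the limit. If $\nu\cdot\nu^*\le0$, the rays $x-t\nu^*$ stay in the limit source and $U_\infty$ is nonincreasing along them. This is impossible, so $\nu\cdot\nu^*>0$.

Multiplying $L$ by bounded matrices with bounded inverses, we can therefore arrange $\nu=\nu^*=e_n$ along the sequence. Then $D_nU_\infty\ge0$, and the even extension of $U_\infty$ across $\{x_n=0\}$ is convex.

*The limit.* In both cases we have a convex function on $\mathbb R^n$ whose gradient pushes Lebesgue measure to a multiple of itself. It is an Aleksandrov solution of $\det D^2U_\infty=\text{const}>0$. By the Jörgens–Calabi–Pogorelov theorem, every such entire solution is a quadratic polynomial (see [F]).

So $U_\infty=\frac12x\cdot Qx$, and this is even in $x_n$ in case (II). Finally we replace $L$ by $tLQ^{-1/2}$, with scalars $t\to1$ chosen to make $g(0)=1$. $\square$

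## 6. Global Sobolev estimates

We complete the proof of Theorem 1.3(ii) by a covering argument in the spirit of [C1]. Write $S_h[x]=S_h(Tx)$ and
$$N(x,h)=\max\Big\{\frac h{|x'-x|^2}:d(x',x)=h\Big\},\qquad\Theta(x)=\sup_{h>0}N(x,h),$$
where the maximum of the empty set is zero. Second difference quotients of $u$ at $x$ are bounded by $2\Theta(x)+C$. It therefore suffices to bound $\Theta$ in $L^p$.

By (3.6) there is $K\ge1$ such that $x'\in S_{Kh}[x]$ whenever $S_{2h}[x']$ meets $S_h[x]$.

**Lemma 6.1.** *There is $C_0\ge1$ with the following property. If $\tau>0$, $h\le h_0(\tau)$ and $\operatorname{dist}(x,\partial\Omega)\ge h^{1/4}$, then*
$$C_0^{-1}N(x,h)\le N(x_1,h)\le C_0N(x,h)\quad\text{for all }x_1\in S_{Kh}[x].\tag{6.1}$$
*Moreover, outside a subset of $S_{Kh}[x]$ of measure at most $\tau|S_{h/2}[x]|$,*
$$\sup_{t\le h}N(x_1,t)\le C_0N(x,h).\tag{6.2}$$

*Proof.* It suffices to argue along a subsequence given by Lemma 5.1(I). Let $s$ be the least singular value of $L$. In the rescaled variables, semiconvexity gives $T\to\mathrm{id}$ locally uniformly. Hence
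$$w:=d(\cdot,x_1)/h=\tfrac12|\cdot-x_1|^2+o(1)$$
locally uniformly in both points. The connected set $\{w\le1\}$ thus lies between $B_1(x_1)$ and $B_2(x_1)$. It follows that $N(x_1,h)\approx h/s^2$, which is (6.1).

By (5.1), on any fixed ball $\Delta U$ is the sum of a constant $n-o(1)$ and a nonnegative measure. This measure tends to zero, because $U\to\frac12|x|^2$. By the weak type estimate for the maximal function, all $x_1$ outside a set of measure $o(1)$ satisfy
$$\Delta w(B_r(x_1))\le Cr^n\qquad(r\le4).$$
For these $x_1$, the mean of $w$ over $B_r(x_1)$ is at most $Cr^2$. As $w$ is nonnegative and subharmonic, $w\le C|\cdot-x_1|^2$ in $B_2(x_1)$. Scaling back gives $N(x_1,t)\le Ch/s^2$ for $t\le h$. $\square$

Let $q=p+1$ and $F_\lambda=\{\Theta>\lambda\}$. For large $\lambda$, Theorem 4.1 gives $N(\cdot,t)<\lambda$ whenever $t\ge\frac12\lambda^{-4q}$.

Let $x\in F_\lambda$ with $\operatorname{dist}(x,\partial\Omega)\ge\lambda^{-q}$, and let $h$ be the largest height with $N(x,h)\ge\lambda$. Put $\Lambda=2C_0$. By (6.1), $S_h[x]\subset F_{\lambda/\Lambda}$. Applying (6.2) at height $2h$, and (6.1) at all heights in $[2h,\lambda^{-4q}]$, we obtain
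$$|S_{Kh}[x]\cap F_{\Lambda\lambda}|\le\tau|S_h[x]|.$$
Vitali's selection gives disjoint sections $S_h[x]$ whose enlargements $S_{Kh}[x]$ cover all these points. Since $\Omega$ is Lipschitz, it follows that
$$|F_{\Lambda\lambda}|\le C\lambda^{-q}+\tau|F_{\lambda/\Lambda}|\qquad(\lambda\ge\lambda_0(\tau,p)).$$
Take $\tau=\frac12\Lambda^{-2p}$, multiply by $\lambda^{p-1}$ and integrate over $[\lambda_0,\lambda_1]$. The last term is absorbed, up to a constant. Letting $\lambda_1\to\infty$ gives $\|\Theta\|_{L^p}\le C_p$. With the dual estimate and Theorem 4.1, this proves Theorem 1.3.

## 7. Second derivative estimates

We need an improvement of approximation which is linear in the error. For earlier boundary $\varepsilon$-regularity results see [CF, MO], the latter by harmonic approximation. Here the harmonic approximation comes from (5.1) and its dual.

Let $\mathcal P$ be the set of quadratic polynomials $P$ with $D^2P>0$, $\det D^2P=1$ and $DP(H)=H$. For $H=\mathbb R^n_+$, the last condition means that $P$ is even in $x_n$.

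The next lemma does not use the normalization at the origin. It therefore also applies after a translation in $y$, with corresponding affine changes in $U,V,\tilde c$.

**Lemma 7.1.** *There are $\vartheta,\epsilon_0\in(0,1/20)$, depending on $n$ and $\beta$, with the following property. Suppose that $\epsilon\le\epsilon_0$, that the error in $B_1$ is at most $\epsilon_0\epsilon$, and that $|U-\frac12|x|^2|\le\epsilon$ in $\Omega\cap B_1$. Then there is $P\in\mathcal P$ with*
$$|D^2P-I|\le C_n\epsilon,\qquad|U-P|\le\vartheta^{2+\beta}\epsilon\quad\text{in }\Omega\cap B_{4\vartheta}.$$

*Proof.* Consider a sequence with $\epsilon\to0$ and errors $0<\eta=o(\epsilon)$. Put
$$z=\big(U-\tfrac12|x|^2\big)/\epsilon,\qquad z^*=\big(V-\tfrac12|y|^2\big)/\epsilon.$$
For $y\in\Omega^*\cap B_{7/8}$, the function $U-\tilde c(\cdot,y)+\frac12|y|^2$ differs from $\frac12|\cdot-y|^2$ by at most $\epsilon+\eta$ in $\Omega\cap B_1$. Its sublevel set at height $2\epsilon$ is connected and contains $y+2\eta e_n$, so it lies within $3\sqrt\epsilon$ of $y$. Hence $|z^*(y)|\le2$ and $T^{-1}y-y=o(1)$. By the dual argument, $Tx-x=o(1)$ in $\Omega\cap B_{3/4}$.

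By (5.1), $\Delta z\ge-C\eta/\epsilon$ in $\Omega\cap B_{3/4}$. If $H=\mathbb R^n_+$, then $D_nU\ge-\eta$ there, so $D_nz\ge-3\eta/\epsilon$ on $\{x_n=2\eta\}$. Consequently
$$\hat z(x)=z(x',|x_n|+2\eta)+C\frac\eta\epsilon\big(|x_n|+|x|^2\big)$$
is subharmonic in $B_{2/3}$. If $H=\mathbb R^n$, take $\hat z=z+C\eta|x|^2/\epsilon$. In either case $\hat z-z\to0$ uniformly in $\Omega\cap B_{2/3}$, since $U$ is uniformly Lipschitz. Define $\hat z^*$ in the same way.

Bounded subharmonic functions are locally bounded in $W^{1,2}$, by Caccioppoli's inequality. So along a subsequence $\hat z\to Z$ and $\hat z^*\to Z^*$ in $L^2(B_{3/5})$, and both limits are subharmonic.

On $G=B_{1/2}\cap(H+2\eta e_n)$ we have
$$z(x)+z^*(Tx)=-\frac{|Tx-x|^2}{2\epsilon}+o(1),\qquad Tx-x=\epsilon Dz+O(\eta).$$
Thus $\hat z+\hat z^*\circ T\to0$ in $L^1(G)$. The map $T$ tends uniformly to the identity and distorts measure by a bounded factor. Approximating $Z^*$ by continuous functions, we obtain $\hat z^*\circ T-Z^*\to0$ in $L^1(G)$.

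Hence $Z+Z^*=0$ in $B_{1/2}$, where in the half-space case we use that both are even in $x_n$. It follows that $Z$ is harmonic.

The mean value inequality now gives $\hat z\le Z+o(1)$ and $\hat z^*\le-Z+o(1)$, uniformly in $B_{1/4}$. On the other hand, $U+V\ge\tilde c$ gives
$$z(x)+z^*(x+2\eta e_n)\ge-o(1).$$
Therefore $z-Z\to0$ uniformly in $\Omega\cap B_{1/5}$.

Let $Z_2$ be the second order Taylor polynomial of $Z$ at $0$. Since $|Z|\le1$, we can fix $\vartheta=\vartheta(n,\beta)$ so that $|Z-Z_2|\le\frac12\vartheta^{2+\beta}$ in $B_{4\vartheta}$. As $\Delta Z_2=0$, there is $t=O(\epsilon^2)$ with $P=(\frac12+t)|x|^2+\epsilon Z_2\in\mathcal P$. This $P$ satisfies the conclusion far along the subsequence, and the lemma follows by contradiction. $\square$

**Lemma 7.2.** *Suppose that a rescaled problem has error at most $\eta(r)$ in $B_r$ for all $r\le2$, where $\eta$ is nondecreasing and $\eta(r)/r^\beta$ is nonincreasing. Suppose that $|U-P_0|\le\epsilon$ in $\Omega\cap B_1$, with $P_0\in\mathcal P$ and $D^2P_0=I$. If $\epsilon+\int_0^2\eta(t)\,dt/t\le\epsilon_1(n,\beta)$, then for each $r\le1$ there is $P\in\mathcal P$ with*
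$$|D^2P-I|\le\tfrac1{10},\qquad|DP(0)|\le Cr,\qquad|U-P|\le Cr^2\big(\epsilon r^\beta+\eta(r)\big)\ \text{ in }\Omega\cap B_r.$$

*Proof.* Let $r_k=\vartheta^k$ and $\delta_k=\epsilon r_k^\beta+N\eta(r_k)$, with $N=N(n,\beta)$ large. Then $\delta_{k+1}\ge\vartheta^\beta\delta_k$ and $\sum\delta_k\le C\epsilon_1$.

Suppose that $P_k=p_0+b\cdot x+\frac12x\cdot Qx\in\mathcal P$ satisfies $|Q-I|\le\frac1{10}$ and $|U-P_k|\le\delta_kr_k^2$ in $\Omega\cap B_{r_k}$. We test $U\ge0=U(0)$ at $-r_kb/(2|b|)$, shifted by $2\eta(r_k)r_ke_n$ in the half-space case. This gives $|b|\le r_k$.

Subtract $b\cdot x$ from $U$ and $\tilde c$, and move the constant $p_0$ from $U$ to $V$. Then substitute $\frac12r_kQ^{-1/2}x$ for $x$ and $b+\frac12r_kQ^{1/2}y$ for $y$, and divide by $r_k^2/4$. The new error in $B_1$ is at most $C\eta(r_k)$, so Lemma 7.1 applies with $4\delta_k$ in place of $\epsilon$.

It yields $P_{k+1}$ with the required approximation property and $|D^2P_{k+1}-D^2P_k|\le C\delta_k$. For small $\epsilon_1$ the induction therefore continues indefinitely. $\square$

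We now assume the hypotheses of Theorem 1.2 and return to the original coordinates. We shall show that for every $x_0\in\overline\Omega$ and $r\le r_0$ there is a quadratic polynomial $P$ with
$$|u-P|\le Cr^2\omega(r)\quad\text{in }\Omega\cap B_r(x_0).\tag{7.1}$$

*Boundary points.* By Lemma 5.1(II) there are $b_0>0$ and $\ell_0\ge1$ with the following property. Whenever $\ell\ge\ell_0$ and $\log E(x_0,h)\le b_0\sqrt\ell$, Lemma 7.2 applies after rescaling by a matrix with singular values in $[h^{2/3},h^{1/3}]$.

If $\log E>b_0\sqrt\ell$ throughout $[\ell_0,\ell_1]$, then (4.7) gives $b_0^2\log(\ell_1/\ell_0)\le C$. So every boundary point has an admissible $\ell$ in a fixed bounded interval. The charts are uniformly $C^3$, and (7.1) follows.

Lemma 7.2 also gives $|DP(x_0)-Du(x_0)|\le Cr$. Moreover the matrix $W=D^2P-c_{xx}(x_0,y_0)$ satisfies
$$C^{-1}I\le W\le CI,\qquad\det W=|\det c_{x,y}(x_0,y_0)|\,\frac{f(x_0)}{g(y_0)}+O(r).\tag{7.2}$$

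*Points near the boundary.* Let $\bar x$ be at small distance $t$ from $\partial\Omega$, let $x_0$ be a nearest boundary point, and take $P$ as above with $r=2t$. Semiconvexity and (7.1) give $|Du(\bar x)-DP(\bar x)|\le Ct$. Hence $|T\bar x-Tx_0|\le Ct$. The dual of this estimate gives $\operatorname{dist}(T\bar x,\partial\Omega^*)\ge t/C$.

Pass to normal coordinates at $\bar x$. By (7.1) and (7.2), $U$ is within $Ct^2\omega(t)$ of a quadratic polynomial in $B_{t/C}$. The Hessian $\overline W$ of this polynomial is comparable to $I$ and has determinant $f(0)/g(0)+O(\omega(t))$. Multiplying $\overline W$ by $1+O(\omega(t))$, we make the determinant exactly $f(0)/g(0)$.

Now rescale with $h=(t/C)^2$ and $L=\sqrt h\,\overline W^{-1/2}$. For $t\le t_0$, Lemma 7.2 applies with $H=\mathbb R^n$, $\epsilon=C\omega(t)$ and $\eta(r)=C\omega(tr)$. This gives (7.1) at $\bar x$ for $r\le t/C$. For larger $r$ we use (7.1) at $x_0$ with radius $r+t$.

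*Remaining points.* At distance at least $t_0$ from the boundary, Lemma 5.1(I) allows us to apply Lemma 7.2 at a fixed small height.

Thus (7.1) holds everywhere. Each set $\Omega\cap B_r(x_0)$ contains a ball of radius $r/C$. So the Hessians of the polynomials for radii comparable to $r$, with centres within distance $r$, differ by at most $C\omega(r)$. Summing over dyadic radii, as in Campanato's theorem, we obtain the following.

**Theorem 7.3.** *Under the hypotheses of Theorem 1.2, the potential $u$ belongs to $C^2(\overline\Omega)$, and*
$$|D^2u|\le C,\qquad|D^2u(x)-D^2u(x')|\le C\int_0^{|x-x'|}\frac{\omega(t)}t\,dt.$$
*In the Hölder case the last bound is $C|x-x'|^\alpha$.*

## 8. Completion of the proofs of Theorems 1.1 and 1.2

It remains to identify elliptic solutions with potentials. Let $u\in C^2(\Omega)$ be an elliptic solution of (1.1), (1.2). Its gradient is bounded, so it is Lipschitz on $\overline\Omega$.

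Let $x_0\ne x_1$ be points of $\Omega$ and put $y_0=Tu(x_0)$. Consider $\varphi(t)=u(x_t)-c(x_t,y_0)$ along the segment in the $y_0$-coordinates. We repeat the calculation of (2.2) with $p=Du(x_t)$. There is now an additional positive term $(D^2u-A)\dot x\cdot\dot x$, so $\varphi''>0$ wherever $\varphi'=0$. Since $\varphi'(0)=0$, we have $\varphi'>0$ on $(0,1]$, and
$$u(x_1)-c(x_1,y_0)>u(x_0)-c(x_0,y_0).$$
Thus $Tu$ is injective, and $u$ is a potential for any pair of densities which $Tu$ pushes one to the other. Also $|\det DTu|=\psi$ by (1.1).

For Theorem 1.1 take $f=\psi(\cdot,u,Du)$ and $g=1$. Theorem 3.1 bounds $Du$ in $C^\delta$, so $f$ has a controlled Dini modulus. Theorem 7.3 then gives $u\in C^2(\overline\Omega)$ and (1.4). In the Hölder case $f$ is now bounded in $C^\alpha$, and a second application of Theorem 7.3 gives the $C^{2,\alpha}$ estimate.

For Theorem 1.2, the potential is in $C^2(\overline\Omega)$ by Theorem 7.3. It satisfies $D^2u\ge A$, together with (1.1) and (1.2), and so is elliptic. Its mapping is a homeomorphism with nonvanishing Jacobian on $\overline\Omega$, and has the stated regularity. Any other elliptic solution generates the same optimal mapping, and hence has the same gradient. $\square$

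## 9. An example

We prove Theorem 1.4. The relation between unbounded second derivatives and degenerating pairs of cones is studied in [CFT]. We use Lorentz cones, which are invariant under a noncompact group. Letting the cones open slowly towards the vertex allows the Hessian to drift along this group while both domains remain convex.

Write $Z=(Z_1,Z'',Z_n)$ and set
$$B=\operatorname{diag}(1,0,\dots,0,-1),\qquad Q_\lambda(Z)=Z_1Z_n-\lambda|Z''|^2,\qquad\Pi=\{Z_1+Z_n>0\}.$$
Each $Q_\lambda$ is invariant under $e^{sB}$. Let $\Sigma=\{Z\in\Pi:|Z|=1,\ Q_1(Z)=0\}$. This is a compact manifold, on which $Z''$ vanishes only at $e_1$ and $e_n$.

**A harmonic function.** In the variables $(Z_1,Z_2,Z_n)$ take spherical coordinates $(r,\phi,\chi)$ with polar axis $e_1+e_n$. We place $e_1$ and $e_n$ at $\phi=\pi/4$, with $\chi=0$ and $\chi=\pi$ respectively. The function
$$W(\phi)=\tan^3(\phi/2)\,(3\cos^2\phi+9\cos\phi+8)$$
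solves Legendre's equation of degree 2 and order 3, and $W'(\pi/4)>0$. With $\xi=Z_1+iZ_n$, put
$$z=\operatorname{Re}(\xi^2\log\xi)+Nr^2W(\phi)\cos3\chi.$$
Then $z$ is smooth and harmonic in $\Pi$. It has the form $z=(Z\cdot BZ)\log|Z|+w$, with $w$ homogeneous of degree two. We fix $N$ so large that
$$D_nw(e_1)<-1,\qquad D_1w(e_n)>1.\tag{9.1}$$

**The solution.** Fix $\theta<\theta'<1/2$. For large $t$ put
$$s=t^{\theta'},\qquad\sigma=s',\qquad\lambda=1+K\int_t^\infty\sigma^2,$$
where $K$ will be chosen below. The integral converges because $\theta'<1/2$. All derivatives of $\sigma$ are $o(\sigma^2)$.

Every small $x\ne0$ has a unique representation
$$x=e^{-t}e^{s(t)B}X,\qquad|X|=1.$$
Let $\mathcal U\Subset\Pi$ be a neighbourhood in the unit sphere of $\Pi\cap\{Q_1\ge0\}$. For $X\in\mathcal U$ and a large $t_0$, define
$$u(x)=e^{-2t}\big(\tfrac12+\sigma w(X)\big),\qquad\Omega_0=\{x:t>t_0,\ X\in\mathcal U,\ Q_\lambda(X)>\sigma X\cdot BX\}.$$

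Near a level $t=t_1$, with $s_1=s(t_1)$, we use the normalized coordinates $e^{t_1}e^{-s_1B}x$ in the source and $e^{t_1}e^{s_1B}y$ in the target. Both are denoted by $Z$. In the source, $e^{-2(t-t_1)}=|e^{-(s-s_1)B}Z|^2$. So for $\frac12\le|Z|\le2$, in every $C^k$ norm,
$$t-t_1=-\log|Z|+O(\sigma),\qquad e^{2t_1}u=\tfrac12|Z|^2+\sigma(t_1)z(Z)+O(\sigma^2).\tag{9.2}$$
Since $\Delta z=0$ and $\det e^{sB}=1$, it follows that in the original coordinates
$$D^2u>0,\qquad f:=\det D^2u=1+O(\sigma^2),\qquad D_{nn}u=e^{2s}(1+o(1))\to\infty.\tag{9.3}$$

Direct differentiation gives $Du=e^{-t}e^{-sB}X^*$, where
$$X^*=kX+\sigma Dw(X),\qquad k=\frac{1-\sigma'w+\sigma^2Dw\cdot BX}{1-\sigma X\cdot BX}.$$
On the lateral boundary of $\Omega_0$ we have $Q_\lambda(X)=\sigma q(X)$, with $q(Z)=Z\cdot BZ$. Hence
$$Q_\lambda(X^*)=\sigma\big[k^2q(X)+kDQ_\lambda(X)\cdot Dw+\sigma Q_\lambda(Dw)\big].$$
The points $X^*$ form a smooth perturbation of $\Sigma$, depending on the parameter $\varrho=(\lambda,\sigma,\sigma')\to(1,0,0)$. We may therefore write the bracket as $q^*(X^*;\varrho)$, where $q^*$ is smooth and homogeneous of degree two in its first argument. At the limiting parameter, (9.1) gives
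$$q^*(e_1)=1+D_nw(e_1)<0,\qquad q^*(e_n)=-1+D_1w(e_n)>0.\tag{9.4}$$

**Convexity.** In normalized coordinates, the lateral boundary and its image have the defining functions
$$\Psi=Q_\lambda(Z)-\sigma q\big(e^{-(s-s_1)B}Z\big),\qquad\Psi^*=Q_\lambda(Z)-\sigma q^*\big(e^{(s-s_1)B}Z;\varrho\big),$$
which are positive on the inner side. Here $t$ is regarded as a function of $Z$, carried to the target by $Du$. By (9.2), $t-t_1=-\log|Z|+O(\sigma)$ in the target too.

At fixed $Z$, the $t$-derivatives of these two expressions are $\sigma^2(m+o(1))$ and $\sigma^2(m^*+o(1))$ in every $C^k$ norm, where
$$m=K|Z''|^2+2|BZ|^2,\qquad m^*=K|Z''|^2-Dq^*\cdot BZ.$$
By homogeneity and (9.4), $m^*(e_1)=-2q^*(e_1)>0$ and $m^*(e_n)=2q^*(e_n)>0$. We now fix $K$ so large that $m,m^*>0$ on $\Sigma$.

The rest of the calculation is the same for both surfaces. In $C^2$, the function $\Psi$ is the sum of a homogeneous function of degree two and $-\sigma^2(m\log|Z|+o(1))$. Thus
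$$\mu:=2\Psi-Z\cdot D\Psi=\sigma^2(m+o(1))\ \text{ in }C^1,\qquad D^2\Psi\,Z=D\Psi-D\mu.$$
On $\{\Psi=0\}$ the vector $Z'=Z+\mu D\Psi/|D\Psi|^2$ is tangent, and
$$D^2\Psi(Z',Z')=-3\mu+2\mu+o(\sigma^2)=-\sigma^2(m+o(1)).$$
For unit tangent vectors $\tau\perp Z$ we have $D^2\Psi(Z',\tau)=O(\sigma^2)$. Also $D^2\Psi(\tau,\tau)\le-1/C$, because $\Psi\to Q_1$ and $Q_1$ has signature $(1,n-1)$. So for large $t_0$ both lateral surfaces have positive principal curvatures.

By (9.2) the same is true of the cap $\{t=t_0\}$ and its image, which meet the lateral surfaces transversally. We round both edges at once. Take defining functions $\Psi_1,\Psi_2$ for the two pieces of $\partial\Omega_0$. After replacing them by $1-e^{-N'\Psi_i}$ with $N'$ large, both $\Psi_i$ and $\Psi_i\circ(Du)^{-1}$ have negative definite Hessians near the edges. Replace $\min\{\Psi_1,\Psi_2\}$ there by a smooth, concave, monotone regularization of the minimum, and call the resulting domain $\Omega$.

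A domain in $\mathbb R^n$, $n\ge3$, whose boundary is smooth and positively curved away from the origin, is convex. Indeed, let $x,x'$ be points of the domain not collinear with $0$. Join them by a path in the domain which meets the line through $0$ and $x$ only at $x$. The segments from $x$ to points of the path miss the origin, so none of them can be the first to touch the boundary. The remaining pairs follow by approximation.

Hence $\Omega$ is convex. By (9.3), $Du$ is then injective on $\overline\Omega$, with $Du(0)=0$. By the same observation, $\Omega^*=Du(\Omega)$ is convex.

**Regularity of the data.** At level $t_1$ on $\partial\Omega$ we have
$$D_n\Psi=Z_1-\sigma D_nq+O(\sigma^2),\qquad Z_1Z_n\ge\sigma q.$$
Since $D_nq(e_n)=2q(e_n)<0$, these give $D_n\Psi\ge\sigma/C$ near $e_n$. Elsewhere near $\Sigma$, $Z_1$ is bounded below by a positive constant, so the inequality holds throughout. In the same way, $q^*(e_1)<0$ gives $D_1\Psi^*\ge\sigma/C$.

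The inner normals in the original coordinates are parallel to $e^{-sB}D\Psi$ and $e^{sB}D\Psi^*$. So the unit inner normals satisfy
$$|\nu-e_n|+|\nu^*-e_1|\le Ce^{-s}/\sigma.\tag{9.5}$$
In particular both domains are $C^1$.

Now $|x|$ and $|Du(x)|$ are both $e^{-t(1+o(1))}$. The gradient of $f$ and the boundary curvatures are $O(e^{2t})$. Consider two points at small distance $r$ from each other. If they are further than $r^{1/4}$ from the origin, these derivative bounds give an oscillation at most $Cr^{1/4}$. Otherwise both have $t\ge\frac15|\log r|$, and we use (9.3) and (9.5).

It follows that the normals have modulus $C\exp(-|\log r|^\theta)$. The density $f$ has modulus $C|\log r|^{2\theta'-2}$, which is Dini. By (9.3), $D^2u$ is unbounded, and Theorem 1.4 is proved. $\square$

By (9.5), $\nu(0)\cdot\nu^*(0)=0$. So obliqueness also fails in this example.
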